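\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Tarry's problem for monomial surfaces]{Tarry's problem and restriction of the Fourier transform to monomial surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singular integral of the multidimensional Tarry problem and the associated Fourier extension operator. For polynomials of degree at most $k_i$ in the variable $x_i$, with $k=\max k_i\ge 3$, we prove that the singular integral converges exactly when $q>1+\frac k2\prod(k_i+1)$. This holds in any number of variables. The upper bound of Arkhipov, Chubarikov and Karatsuba is about twice as large.

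We also treat arbitrary translation invariant systems of monomials in $n$ variables. For all but finitely many of them the convergence exponent lies between $K+1$ and $K+n$, where $K$ is the exponent dictated by scaling. Outside this finite set it equals $K+1$, unless the system is almost invariant under linear changes of two variables. In these cases we also obtain the $L^p\to L^q$ extension estimates in the optimal range, apart from the scaling line.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $D$ be a finite subset of $\N^n=\{0,1,2,\dots\}^n$ containing the unit vectors $e_1,\dots,e_n$. We assume that $D$ is a {\it lower set}: if $\alpha\in D$ and $\beta\le\alpha$ coordinatewise, then $\beta\in D$. Equivalently, the span $V_D$ of the monomials $x^\alpha$, $\alpha\in D$, is translation invariant. The extension operator for the surface $\Phi(x)=(x^\alpha)_{\alpha\in D\setminus\{0\}}$ is
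\[
Tf(\xi)=\int_{[0,1]^n}e^{i\xi\cdot\Phi(x)}f(x)\,dx,\qquad \xi\in\R^{N-1},\quad N=\#D .
\]
We ask for which $p$ and $q$ one has
\begin{equation}\label{ext}
\|Tf\|_{L^q(\R^{N-1})}\le C\|f\|_{L^p([0,1]^n)} .
\end{equation}
The case $f=1$ is known as {\it Tarry's problem}. It asks for the convergence exponent
\[
q(D)=\inf\{q:\ T1\in L^q(\R^{N-1})\}
\]
of the singular integral $\int|T1|^q$. The answers will be expressed in terms of
\[
K_i=\sum_{\alpha\in D}\alpha_i,\qquad K=\max_iK_i .
\]

Two families of lower sets are classical. The first consists of the {\it boxes}
\begin{equation}\label{box}
D=\{\alpha:\ 0\le\alpha_i\le k_i,\ 1\le i\le n\},\qquad k=\max_i k_i,
\end{equation}
for which $N=\prod(k_i+1)$ and $K=kN/2$. Arkhipov, Chubarikov and Karatsuba proved the following.

\begin{theorem}{\rm (\cite{ACK}, Theorems 1.3 and 1.9)}\label{ackthm}
Let $D$ be the box \eqref{box} with $k\ge2$. If $n=1$, then $T1\in L^q$ if and only if $q>K+1$. If $n\ge2$, then $T1\in L^q$ for $q>2K$.
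\end{theorem}

For $n=1$ the full range in \eqref{ext} is due to Drury \cite{Dr}. The second family consists of the simplices $\{|\alpha|\le k\}$.

\begin{theorem}{\rm (\cite{Mo}, \cite{BGZZ})}\label{simplexthm}
Let $D=\{|\alpha|\le k\}$ with $k\ge2$. If $k=2$ or $n=2$, then $q(D)=K+n$.
\end{theorem}

Lower bounds and other partial results may be found in \cite{Ik, Cha, Ja, BS}, and the history is surveyed in \cite{BGZZ}.

Bak and Ham \cite{BH} met this problem in their work on complex curves, which are $2$-dimensional surfaces in $\R^{2d}$. They pointed to the gap between the two halves of Theorem \ref{ackthm} as the kind of obstacle one faces in deciding whether a restriction theorem in high codimension is sharp. Complex curves have since been treated by one-variable methods (see \cite{dD, Wr}). Here we consider the multidimensional problem itself.

\medskip
{\sl Notation.} We write $A\lc B$ if $A\le CB$, where $C$ may depend on $D$, on the exponents, and on the small parameters named in the statement at hand. The constants $c(n)$ and $C_n$ depend on $n$ alone. Lebesgue measure is denoted by $|E|$. For a real polynomial $P$ we put
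\[
E_P=\{x\in[0,1]^n:\ |P(x)|\le1\}.
\]

\medskip
{\sl Boxes.} Our first result closes the gap in Theorem \ref{ackthm} as soon as one of the degrees is at least $3$.

\begin{theorem}\label{boxthm}
Let $D$ be the box \eqref{box}, in any dimension $n$, with $k\ge3$. Then
\[
\int_{\R^{N-1}}|T1(\xi)|^q\,d\xi<\infty\quad\text{if and only if}\quad q>1+\frac k2\prod_{i=1}^n(k_i+1).
\]
The same is true if $k=2$ and only one of the $k_i$ equals $2$.
\end{theorem}

{\sl General lower sets.} The exponents $K+1$ for boxes and $K+n$ for simplices differ because simplices have more symmetries. For $i\ne j$ let $K_{ij}$ be the number of unordered pairs of distinct points of $D$ whose difference is a multiple of $e_i-e_j$. Counting on each line parallel to $e_i-e_j$ gives
\begin{equation}\label{defect}
K_i+K_j-2K_{ij}=\#\{(\alpha,\beta)\in D\times(\N^n\setminus D):\ \alpha-\beta\in\Z(e_i-e_j)\}.
\end{equation}
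This number vanishes exactly when $V_D$ is invariant under linear substitutions in $x_i,x_j$. Let $n_i$ be the size of the largest set of variables which contains $x_i$ and in which all linear substitutions preserve $V_D$.

We order monomials by degree and then lexicographically, with $x_1\prec\dots\prec x_n$. A real polynomial is {\it monic of type $\alpha$} if its leading term is $x^\alpha$.

\begin{theorem}\label{mainthm}
For every $n$ there is a constant $C_n$ with the following property. Let $D\subset\N^n$ be a lower set with $K\ge C_n$. Divide $\{1,\dots,n\}$ into one or more blocks of consecutive indices, so that
\begin{equation}\label{gap}
K_{ij}\le K-C_n\quad\text{whenever $i$ and $j$ lie in different blocks.}
\end{equation}
Let $r_i\ge1$ be the position of $i$ in its block, and put $\kappa=\max_i(K_i+r_i)-1$. Then \eqref{ext} holds whenever
\[
q>\kappa+1\quad\text{and}\quad q>\kappa p'.
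\]

Moreover, if there is only one block, each component $x^\alpha$ of $\Phi$ may be replaced by any monic polynomial of type $\alpha$. The constant in \eqref{ext} is then independent of the coefficients of these polynomials.
\end{theorem}

The condition $K\ge C_n$ excludes finitely many lower sets in each dimension.

\begin{corollary}\label{cor}
Let $D\subset\N^n$ be a lower set with $K\ge C_n$.

$(i)$ We have $K+1\le q(D)\le K+n$.

$(ii)$ Suppose that the $K_i$ are distinct, or that $K_{ij}\le K-C_n$ for all $i\ne j$. Then $q(D)=K+1$. The estimate \eqref{ext} holds for $q>\max(K+1,Kp')$, and fails if $q\le K+1$ or $q<Kp'$. This applies to all but finitely many boxes in $\N^n$.

$(iii)$ Let $\Pi\subset[0,\infty)^n$ be a convex body such that $0\le y\le x\in\Pi$ implies $y\in\Pi$. If $D=\lambda\Pi\cap\N^n$ with $\lambda$ sufficiently large, then $q(D)=\max_i(K_i+n_i)$.
\end{corollary}

\begin{remark}
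Theorem \ref{boxthm} leaves out the multilinear boxes, and the boxes whose largest degree is $2$ and is repeated. We do not treat the line $q=Kp'$, and we have made no attempt to obtain a good value of $C_n$.
\end{remark}

{\sl The dual estimate.} By duality, \eqref{ext} is the restriction estimate
\[
\|\widehat g\circ\Phi\|_{L^{p'}([0,1]^n)}\le C\|g\|_{L^{q'}(\R^{N-1})}.
\]

{\sl A homogeneity argument.} Let $f$ be the characteristic function of $\{x_i\le\delta\}$. Then $|Tf(\xi)|\gc\delta$ when each $|\xi_\alpha|$ is at most a small multiple of $\delta^{-\alpha_i}$. So \eqref{ext} implies $\delta^{1-K_i/q}\lc\delta^{1/p}$, and hence $q\ge Kp'$.

\medskip
{\sl Organization of this paper.} The lower bounds for $q(D)$ are proved in Section 2. Section 3 contains the main new estimate behind Theorem \ref{mainthm}. It says that for sets which are not concentrated near a hyperplane the scaling exponent $K$ improves to $(1-c(n))K$. In Section 4 we convert this into a multilinear extension estimate, losing $O(N+n)$ in the exponent. For large $D$ the gain exceeds the loss. Section 5 exploits condition \eqref{gap}. Theorem \ref{mainthm} and Corollary \ref{cor} are proved in Section 6. Theorem \ref{boxthm} is proved in Section 7, by an induction on $n$ which is independent of Sections 3--6.

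\section{Optimality of the exponents}

The examples below are phases which are nearly constant on a slab; compare \cite{ACK, Ik, BGZZ, BS}. The relation between $T1$ and sublevel sets for $q>N$ was pointed out in \cite{BGZZ}.

\begin{proposition}\label{lower}
Let $q=K_i+n_i$ for some $i$, and assume $q>N$. Then $T1\notin L^q$.
\end{proposition}

Since $|T1|\le1$, the singular integral then diverges for all smaller $q$ too.

\begin{proof}
Suppose $T1\in L^q$. Choose a Schwartz function $\psi\ge\chi_{[-1,1]}$ with $\widehat\psi$ supported in $[-1,1]$. For $P=\xi_0+\xi\cdot\Phi$ we have
\[
|E_P|\le\int_{[0,1]^n}\psi(P(x))\,dx=\frac1{2\pi}\int\widehat\psi(s)e^{is\xi_0}\,T1(s\xi)\,ds .
\]
Apply the Hausdorff--Young inequality in $\xi_0$ and then Minkowski's inequality in $\xi$. Since $q>N$, this gives
\begin{equation}\label{subl}
\Big(\int_{V_D}|E_P|^q\,dP\Big)^{1/q}\lc\Big(\int_{-1}^1|s|^{-\frac{N-1}{q-1}}\,ds\Big)^{1/q'}\|T1\|_q<\infty .
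\end{equation}

Let $r=n_i$, and let $\pi$ be the projection onto the $r$ variables in the definition of $n_i$. For almost all $z_1,\dots,z_r\in[\frac14,\frac34]^n$ the points $\pi z_j$ span an affine hyperplane $H\subset\R^r$. Given $z_0\in[0,1]^n$, put $\delta=\operatorname{dist}(\pi z_0,H)$ and
\[
\sigma=\{x\in[0,1]^n:\ \operatorname{dist}(\pi x,H)\le\delta\}.
\]
Then $|\sigma|\gc\delta$. A rigid motion in these $r$ variables preserves $V_D$ and takes $H$ to $\{x_i=0\}$. Hence the set of $P\in V_D$ with $\sigma\subset E_P$ has measure $\gc\delta^{-K_i}$. Writing $|E_P|^{r+1}$ as an integral over $(z_0,\dots,z_r)$, we obtain
\[
\int_{V_D}|E_P|^q\,dP\gc\int\delta^{q-r-1-K_i}\,dz_0\cdots dz_r=\int\delta^{-1}\,dz_0\cdots dz_r=\infty .
\]
This contradicts \eqref{subl}.
\end{proof}

\section{A lower bound for Chebyshev constants}

We will use three standard facts.

\smallskip
(R) {\sl The Remez inequality} \cite{BrG}. If $G\subset[-1,1]^n$ and $P$ has degree at most $m$, then the coefficients of $P$ are $O_m(|G|^{-m}\sup_G|P|)$.

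\smallskip
(F) Let $L$ be a symmetric convex set in a Euclidean space which is filtered by subspaces. Intersect $L$ with each subspace, and take the image modulo the next smaller one. By Fubini's theorem, $|L|$ is at most a constant times the product of the volumes of these images.

\smallskip
(W) Let the monomials be orthonormal. For a finite set $A\subset\N^n$ and an invertible matrix $g$ put
\[
\|g\|_A=\Big|\bigwedge_{\alpha\in A}(x^\alpha\circ g)\Big| .
\]
The set of $(c_\alpha)$ with $|\sum_Ac_\alpha\,x^\alpha\circ g|\le1$ has volume comparable to $\|g\|_A^{-1}$. Multiplying $g$ on the right by an orthogonal matrix changes $\|g\|_A$ by a bounded factor. If $g$ is lower triangular with positive diagonal $a=(a_1,\dots,a_n)$, then $a^{-\alpha}x^\alpha\circ g$ is monic of type $\alpha$, so $\|g\|_A\ge\prod_Aa^\alpha$.

\smallskip
The {\it Chebyshev constants} of a set $G\subset[-1,1]^n$ are
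\[
t_G(\alpha)=\inf\{\sup\nolimits_G|P|:\ P\text{ is monic of type }\alpha\}.
\]
They satisfy $t_G(\alpha)\le1$ and $t_G(\alpha+\beta)\le t_G(\alpha)t_G(\beta)$. These constants and the resulting convexity go back to Zaharjuta \cite{Za}.

Fix $c_0>0$. We call sets $G_0,\dots,G_n\subset[-1,1]^n$ {\it transversal} if every simplex with vertices $z_j\in G_j$ has volume at least $c_0$. Implied constants may depend on $c_0$.

\begin{proposition}\label{cheb}
There is $c=c(n)\in(0,1)$ such that the following holds for every lower set $D\subset\N^n$. If $G_0,\dots,G_n$ are transversal, $|G_j|\ge\mu$ for all $j$, and $G=\bigcup G_j$, then
\[
\prod_{\alpha\in D}t_G(\alpha)\gc\mu^{(1-c)K}.
\]
\end{proposition}

With $c=0$ this is an inequality of the type studied by Oberlin \cite{Ob} and Gressman \cite{Gre}, and it is sharp for a slab. What matters here is that the gain $c$ does not depend on $D$. We first replace sets by polynomial charts.

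\begin{lemma}\label{chart}
Let $\eps>0$, and let $G\subset[-1,1]^n$ satisfy $|G|\ge\mu$, where $0<\mu\le1$. Let $P_1,\dots,P_M$ have degree at most $m$, with $|P_l|\le1$ on $G$. Then there is a polynomial map $\varphi:\R^n\to\R^n$ with
\[
\varphi(0)\in G,\qquad|\det\varphi'(0)|\gc\mu^{1+\eps},
\]
such that the degrees and coefficients of $\varphi$ and of all $P_l\circ\varphi$ are $O(1)$. The constants depend only on $n,m,M,\eps$.
\end{lemma}

\begin{proof}
Fix a positive integer $r\ge nm/\eps$. We use the Yomdin--Gromov lemma (see \cite{Gro, Bu}): an $n$-dimensional semialgebraic subset of a unit cube is covered by the images of boundedly many maps from $(0,1)^n$ into the set, with derivatives up to order $r$ bounded by $1$. The number of maps depends only on $r$, the ambient dimension, and the number and degrees of the defining polynomials.

Apply this to the graph of $(P_1,\dots,P_M)$ over $\{x\in[-1,1]^n:\max|P_l|\le1\}$. By the area formula, the $x$-component $\psi$ of one of the maps satisfies $\psi(y)\in G$ and $|\det\psi'(y)|\gc\mu$ at some point $y$.

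Let $\widetilde\psi(u)$ be the Taylor polynomial of degree $r$ of $\psi(y+u)$. The coefficients of $P_l\circ\widetilde\psi$ of degree at most $r$ are Taylor coefficients of $P_l\circ\psi$, so they are bounded. The others are $O(\mu^{-m})$ by (R). Take $\varphi(u)=\widetilde\psi(\mu^{\eps/n}u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cheb}] We divide the proof into four steps.

\medskip
\noindent{\sl Step 1. Passage to a limit.}
By (R), $\mu^{|\alpha|}\lc t_G(\alpha)\le1$. So it suffices to consider sequences of configurations with $\mu\to0$. After passing to a subsequence, the limit
\[
w(\alpha)=\lim\frac{\log t_G(\alpha)}{\log\mu}
\]
exists for every $\alpha\in\N^n$. It is nonnegative and superadditive, hence nondecreasing. It is enough to show that
\begin{equation}\label{goal}
\sum_{\alpha\in D}w(\alpha)\le(1-2c)K .
\end{equation}

\noindent{\sl Step 2. A bound on the diagonal.}
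Let $\one=(1,\dots,1)$. We claim that
\begin{equation}\label{diag}
w(j\one)\le j,\qquad j\ge1 .
\end{equation}
Let $P$ be monic of type $j\one$ with $\tau=\sup_G|P|\le2t_G(j\one)$, and apply Lemma \ref{chart} to $P/\tau$. The map $\varphi$ sends the unit polydisc of $\C^n$ into a fixed polydisc $\Omega$ centered at $0$, and $|P|\lc\tau$ on the image. By B\'ezout's theorem $\varphi$ has bounded generic multiplicity. Since $|\det\varphi'|^2$ is subharmonic, the image has volume $\gc\mu^{2+2\eps}$. Thus, for $0<\gamma<1/j$,
\begin{equation}\label{cx}
\tau^{-2\gamma}\mu^{2+2\eps}\lc\int_\Omega|P|^{-2\gamma}.
\end{equation}

The function $|z^{j\one}|^{-2\gamma}$ is locally integrable on $\C^n$ for all $\gamma<1/j$. By the semicontinuity theorem of Demailly and Koll\'ar (\cite{DK}, Theorem 0.2), $\int_\Omega|Q|^{-2\gamma}$ is therefore bounded for all $Q$ of degree at most $nj$ which are sufficiently close to $z^{j\one}$.

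Choose positive integers $\omega_i$ with $\omega\cdot\beta<j|\omega|$ for all $\beta\prec j\one$, where $|\omega|=\sum\omega_i$. The coefficients of $P$ are $O(\mu^{-nj})$. So if $R$ is a large multiple of $\mu^{-nj}$, we may take
\[
Q(z)=R^{-j|\omega|}P(R^{\omega_1}z_1,\dots,R^{\omega_n}z_n).
\]
Changing variables, we see that the right side of \eqref{cx} is $O(R^{2|\omega|(1-\gamma j)})$. Letting $\mu\to0$ gives
\[
\gamma\,w(j\one)\le1+\eps+nj|\omega|(1-\gamma j).
\]
Now let $\eps\to0$ and $\gamma\to1/j$ to get \eqref{diag}.

For $x\in[0,\infty)^n$ define
\[
W(x)=\sup_{s>0}\frac{w(\lfloor sx\rfloor)}s=\lim_{s\to\infty}\frac{w(\lfloor sx\rfloor)}s .
\]
The two expressions agree by superadditivity. The function $W$ is finite, nondecreasing, concave and homogeneous of degree one. It satisfies $w\le W$ and $W(\one)\le1$.

\medskip
\noindent{\sl Step 3. A gain on average.}
Let $\Sigma$ be the simplex with vertices $0,e_1,\dots,e_n$. We claim that for some $c_1=c_1(n)>0$,
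\begin{equation}\label{avg}
\int_\Sigma W\le(1-c_1)\frac{|\Sigma|}{n+1}.
\end{equation}

Fix $d\ge1$. For $|\alpha|\le d$ choose $P_\alpha$ monic of type $\alpha$ with $\tau_\alpha=\sup_G|P_\alpha|\le2t_G(\alpha)$. Lemma \ref{chart}, applied to $G_j$ and the $P_\alpha/\tau_\alpha$, gives charts $\varphi_j$ with $z_j=\varphi_j(0)\in G_j$. Let $L$ be the set of polynomials $P$ of degree at most $d$ for which all coefficients of all $P\circ\varphi_j$ are at most $1$ in absolute value. It contains a fixed multiple of each $P_\alpha/\tau_\alpha$, so
\begin{equation}\label{Llower}
|L|\gc\prod_{|\alpha|\le d}t_G(\alpha)^{-1}.
\end{equation}

Let $\lambda_0,\dots,\lambda_n$ be the barycentric coordinates for $z_0,\dots,z_n$. We estimate $|L|$ in the basis $\lambda^\beta$, $\beta\in\N^{n+1}$, $|\beta|=d$. By transversality the change of basis and its inverse are bounded. Let $F_m$ be the span of the $\lambda^\beta$ with $\max_i\beta_i\le d-m$, and put
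\[
A_{j,m}=\{\beta:\ \beta_j=\max\nolimits_i\beta_i=d-m\}.
\]
A polynomial $P=\sum c_\beta\lambda^\beta\in F_m$ vanishes to order at least $m$ at $z_j$. The part of degree $m$ of $P\circ\varphi_j$ is
\[
\Big(\sum_{\beta\in A_{j,m}}c_\beta\prod_{i\ne j}\lambda_i^{\beta_i}\Big)\circ g_j ,
\]
where $g_j$ is the derivative at $0$ of $(\lambda_i\circ\varphi_j)_{i\ne j}$. The matrix $g_j$ is bounded, and $|\det g_j|\gc\mu^{1+\eps}$.

Regard $A_{j,m}$ as a subset of $\N^n$ by deleting the $j$th entry. It is invariant under permutations, so (W) gives
\[
\|g_j\|_{A_{j,m}}\gc\mu^{(1+\eps)m\,\#A_{j,m}/n}.
\]
Since $g_j$ is bounded, the same lower bound holds for $\|g_j\|_A$ whenever $A\subset A_{j,m}$. To bound the image of $L\cap F_m$ in $F_m/F_{m+1}$, we integrate successively over the coefficients in $A_{0,m}$, over those in $A_{1,m}\setminus A_{0,m}$, and so on. Together with (F) and \eqref{Llower} this yields, as $\mu\to0$ and $\eps\to0$,
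\[
\sum_{|\alpha|\le d}w(\alpha)\le\frac1n\sum_{j,m}m\,\#A_{j,m}.
\]
Only $O(d^{n-1})$ of the $\beta$ have two maximal entries. Dividing by $d^{n+1}$ and using Fatou's lemma, we get
\[
\int_\Sigma W\le\frac1n\int_\Sigma\big(1-\max(x_0,\dots,x_n)\big)\,dx,\qquad x_0=1-\sum_{i=1}^nx_i .
\]
The maximum exceeds $1/(n+1)$ almost everywhere, which proves \eqref{avg}.

\medskip
\noindent{\sl Step 4. Completion of the proof.}
Put $u_i=e_i+\rho\one$. The simplex $\Sigma'$ with vertices $0$ and $u_i/(1+n\rho)$ lies in $\Sigma$, and $|\Sigma'|\to|\Sigma|$ as $\rho\to0$. By concavity, the mean of $W$ over $\Sigma'$ is at least its mean over the vertices. So by \eqref{avg} we can fix $\rho=\rho(n)\in(0,1)$ with
\[
\sum_iW(u_i)\le1-c_1/2 .
\]
Take a supporting linear function for $W$ at $\one$. Thus $W(x)\le v\cdot x$, where $v_i\ge0$ and $\sum v_i=W(\one)\le1$. In particular,
\begin{equation}\label{lin}
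\sum_Dw(\alpha)\le\sum_iv_iK_i\le K .
\end{equation}
If $\sum v_i\le1-c_1/4$, then \eqref{goal} follows. Otherwise there is an $i$ with $v_i-W(u_i)\ge c_1/(4n)$. If $K_i\le K/2$, then \eqref{goal} again follows from \eqref{lin}.

So assume $K_i>K/2$. Since $\sum_D|\alpha|\le nK$, the points of $D$ with $\alpha_i\ge|\alpha|/(4n)$ contribute at least $K/4$ to $K_i$. For such a point replace $\alpha_l$ by $\lfloor\rho\alpha_l/(4n)\rfloor$, for all $l\ne i$. The new point $\beta$ lies in $D$ and satisfies $\beta\le\beta_iu_i$. Each $\beta$ arises at most $(1+4n/\rho)^{n-1}$ times. Hence the sum of $\beta_i$ over these points $\beta$ is at least $c_2(n)K$. For each of them,
\[
v\cdot\beta-w(\beta)\ge\beta_i\big(v_i-W(u_i)\big)\ge\frac{c_1}{4n}\,\beta_i .
\]
This improves \eqref{lin} by $c_1c_2K/(4n)$, and \eqref{goal} follows.
\end{proof}

\section{Jacobian bound and a multilinear estimate}

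In this section $\Phi=(\phi_\alpha)_{\alpha\in D\setminus\{0\}}$, where $\phi_\alpha$ is any monic polynomial of type $\alpha$. All constants are independent of the coefficients. Let $\phi_\alpha^*$ be the homogeneous part of $\phi_\alpha$ of degree $|\alpha|$. With $c$ as in Proposition \ref{cheb}, put
\[
\|\Phi\|=\Big|\bigwedge_\alpha\phi_\alpha^*\Big|\ge1,\qquad b=\Big(1-\frac c2\Big)K,\qquad\eta=\frac c{2n}.
\]
For a tuple of points $z_I=(z_j)_{j\in I}$, let $J(z_I)$ be the largest absolute value of a determinant formed from $N-1$ of the vectors $\partial_l\Phi(z_j)$. The vectors $\partial_l\Phi(x)$, $x\in\R^n$, span $\R^{N-1}$. So $J(z_I)>0$ almost everywhere if $\#I\ge N-1$.

Let $U_1,\dots,U_s\subset[-1,1]^n$ be balls, any $n+1$ of which are transversal. Put $U_{s+j}=U_j$.

\begin{lemma}\label{jac}
If $I\subset\{1,\dots,2s\}$ and $\#I\ge b+N+2n$, then
\[
\int_{\prod_{j\in I}U_j}J(z_I)^{-1}\,dz_I\lc\|\Phi\|^{-\eta}.
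\]
\end{lemma}

\begin{proof}
We may restrict the integral to the region where a given determinant is the largest. It involves at most $N-1$ of the points. Fix these points, and let $\Delta>0$ be its absolute value. Let $\xi^1,\dots,\xi^{N-1}$ be the basis dual to its columns. By Cramer's rule, all the other points lie in
\[
G=\{x\in[-1,1]^n:\ |\xi^m\cdot\partial_l\Phi(x)|\le1\text{ for all }l,m\}.
\]
The symmetric convex set
\[
L=\{\xi:\ |\xi\cdot\partial_l\Phi|\le1\text{ on $G$ for all }l\}
\]
contains the $\xi^m$, so $|L|\gc1/\Delta$.

Let $\mu$ be the $(n+1)$st largest of the numbers $|G\cap U_j|$, $1\le j\le s$. Assuming $\mu>0$, we bound $|L|$ from above in two ways.

First, suppose that $\xi\in L$ and that $\xi\cdot\Phi$ has leading term $\xi_\alpha x^\alpha$. Choose $l$ with $\alpha_l\ge1$. Then $\xi\cdot\partial_l\Phi$ has leading term $\alpha_l\xi_\alpha x^{\alpha-e_l}$, so
\[
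|\xi_\alpha|\le t_G(\alpha-e_l)^{-1}\le t_G(\alpha)^{-1}.
\]
By (F) and Proposition \ref{cheb}, $|L|\lc\mu^{-(1-c)K}$.

Second, if $\xi\in L$ and $\xi\cdot\Phi$ has degree at most $m$, then $|\sum_{|\alpha|=m}\xi_\alpha\phi_\alpha^*|\lc\mu^{-m}$ by (R). Applying (F) to the filtration by degree gives $|L|\lc\|\Phi\|^{-1}\mu^{-nK}$.

The geometric mean of these bounds, with weights $1-\eta$ and $\eta$, shows that
\[
\mu^b\lc\Delta\,\|\Phi\|^{-\eta}.
\]
This is also true if $\mu=0$. There remain at least $b+2n$ points to be integrated, and all but $2n$ of them range over sets of measure at most $\mu$. So the integral in these points is $O(\mu^b/\Delta)=O(\|\Phi\|^{-\eta})$.
\end{proof}

\begin{proposition}\label{multi}
If $2s\ge b+2N+2n$ and $|f_j|\le\chi_{U_j}$, then
\[
\int_{\R^{N-1}}\prod_{j=1}^s\Big|\int e^{i\xi\cdot\Phi(x)}f_j(x)\,dx\Big|^2d\xi\lc\|\Phi\|^{-\eta}.
\]
\end{proposition}

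\begin{proof}
Let $\nu$ be the image of Lebesgue measure on $U_1\times\dots\times U_{2s}$ under the map
\[
z\mapsto\sum_{j=1}^s\big(\Phi(z_j)-\Phi(z_{s+j})\big).
\]
Insert a wide Gaussian in $\xi$ and expand the squares. This shows that it suffices to bound the density of $\nu$ by $C\|\Phi\|^{-\eta}$.

Split the domain according to which maximal minor of the derivative of this map is the largest. On one piece, let $I$ index the points which are not involved in that minor. Then the minor is at least $J(z_I)$ in absolute value, and $\#I\ge2s-N$. Fix all scalar variables except the $N-1$ which belong to the minor, and change variables in the latter. The multiplicity is bounded, by B\'ezout's theorem. So this piece contributes at most $C\int J(z_I)^{-1}dz_I$ to the density, and Lemma \ref{jac} applies.
\end{proof}

\section{A lower bound for oblique rescalings}

Fix blocks as in Theorem \ref{mainthm}, and put $K_i'=\max(K_i,K-n)$. Since $r_i\le n$ and $\kappa\ge K$,
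\begin{equation}\label{Kprime}
K_i'+r_i-1\le\kappa .
\end{equation}
A lower triangular matrix $\ell$ with positive diagonal $a$ can be written uniquely as
\begin{equation}\label{factor}
\ell=\operatorname{diag}(a)\,h\,u .
\end{equation}
Here $h$ and $u$ are lower triangular and unipotent, $h$ is block diagonal, and the diagonal blocks of $u$ are identity matrices. Let $|u|\ge1$ be the largest absolute value of an entry of $u$.

\begin{lemma}\label{oblique}
Assume \eqref{gap}, and suppose that $C_n'=(C_n-n)/n^2-n$ is positive. If the entries of $\ell$ are $O(1)$, then
\[
\|\ell\|_D\gc|u|^{C_n'}\prod_ia_i^{K_i'}.
\]
\end{lemma}

\begin{proof}
For a single block this follows from (W), so assume there are several. Let $d_j(S)$ be the distance from the $j$th row of $\ell$ to the span of the rows indexed by $S$. Then $a_j=d_j(\{1,\dots,j-1\})$. Let $S_j$ be the set of predecessors of $j$ in its block, and put
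\[
\widehat a_j=d_j(S_j),\qquad\Theta=\prod_j\widehat a_j/a_j .
\]
The product of $\widehat a_j/a_j$ over a block is the norm of the wedge product of the corresponding rows of $u$. Every entry of these rows is, up to sign, one of their maximal minors or zero. Hence $\Theta\ge|u|$.

Add the indices of the earlier blocks to $S_j$ one at a time. This expresses $\Theta$ as a product of fewer than $n^2$ ratios
\[
\Lambda=d_j(S)/d_j(S\cup\{i\}),\qquad S=S_j\cup\{1,\dots,i-1\},
\]
where $i$ lies in an earlier block than $j$. Fix $i,j$ with $\Lambda\ge\Theta^{1/n^2}$.

List the indices in the order $S$, $i$, $j$, the rest, keeping the natural order within $S$ and within the rest. Apply the Gram--Schmidt process to the rows in this order. In the resulting orthonormal coordinates $y_l$, the matrix is triangular with some positive diagonal $a'$. Since $S_l$ precedes $l$ in the new list, we have $a_l'\le\widehat a_l$. Also $\prod a_l'=\prod a_l$. Modulo the variables in $S$, the rows $i$ and $j$ are
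\[
a_i'y_i\quad\text{and}\quad a_j'(y_j+vy_i),\qquad1+v^2=\Lambda^2 .
\]

Grade wedge products of monomials by the total degree in each $y_l$, $l\ne i,j$, and by the joint degree in $y_i,y_j$. Deleting all off-diagonal entries except $a_j'v$ picks out one homogeneous component of $\bigwedge_Dx^\alpha\circ\ell$, so it does not increase the norm. What remains is $\prod(a_l')^{K_l}$ times a product over the lines parallel to $e_i-e_j$.

Suppose that on one such line $\alpha_i+\alpha_j=m$, and that the points of $D$ have $\alpha_j=b_1,\dots,b_d$. Consider the coefficient matrix of the polynomials $y_i^{m-b_t}(y_j+vy_i)^{b_t}$, $1\le t\le d$. One of its maximal minors is $1$. The minor corresponding to the powers $0,\dots,d-1$ of $y_j$ is a nonzero constant times $v^{\sum b_t-\binom d2}$. The sum of these exponents over all lines is $K_j-K_{ij}$. Since $a_j'\Lambda=d_j(S)\lc1$ and all $a_l'\lc1$, we get
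\[
\|\ell\|_D\gc\Lambda^{K_j-K_{ij}}\prod_l(a_l')^{K_l}\gc\Lambda^{K_j'-K_{ij}}\prod_l(a_l')^{K_l'}.
\]
By \eqref{gap}, $K_j'-K_{ij}\ge C_n-n$. Finally, since $-n\le K_l'-K\le0$,
\[
\prod_l(a_l'/a_l)^{K_l'}=\prod_l(a_l'/a_l)^{K_l'-K}\ge\prod_l(\widehat a_l/a_l)^{K_l'-K}\ge\Theta^{-n}.
\]
The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

{\sl Choice of the constants.} At least half of the points of $D$ satisfy $|\alpha|\le2nK/N$. Thus $N\le2(1+2nK/N)^n$, and so $K/N\to\infty$ as $K\to\infty$. We choose $C_n$ so large that $\eta C_n'\ge n^2$, and that $K\ge C_n$ implies
\begin{equation}\label{large}
cK/2\ge2N+2n+1 .
\end{equation}
Put $s=\lfloor K/2\rfloor$. Then $b+2N+2n\le2s\le K$.

Let $F\subset[0,1]^n$ and $|f|\le\chi_F$. We will show that for $q>\kappa+1$ and all small $\eps>0$,
\begin{equation}\label{restricted}
\|Tf\|_q\lc|F|^{1-\kappa/q-2\eps}.
\end{equation}
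For $q>\kappa p'$ the estimate \eqref{ext} then follows by summing over the dyadic level sets of a function in $L^p$.

\medskip
{\sl Reduction to transversal pieces.} The next argument combines the broad--narrow method of Bourgain and Guth \cite{BG} with Wolff's two-ends reduction \cite{Wo}.

A {\it bump} on a closed convex set $C$ is a smooth function $\psi$ supported in $C$ with $|\partial_{v_1}\cdots\partial_{v_m}\psi|\le1$ for $0\le m\le n+1$ and $v_l\in C-C$. This notion is affine invariant. Consider a nonzero product of boundedly many bumps on sets $C_l$, one of which is bounded, and put $\Gamma=\bigcap(C_l-C_l)$. By John's theorem, the product is $O(1)$ times a bump on an ellipsoid lying between $x+\Gamma$ and $x+\sqrt n\,\Gamma$, where $x$ is any point of its support.

For an ellipsoid $\theta$ define
\[
M_\theta(\xi)=\sup\{|T(f\psi)(\xi)|:\ \psi\text{ is a bump on }\theta\}\le|F\cap\theta| .
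\]
Let $\mathcal G$ be the group of maps $g(y)=x_0+\ell y$, with $\ell$ as in \eqref{factor}. Write $|g|=\prod a_i$. A left Haar measure on $\mathcal G$ is
\[
dg=|g|^{-1}dx_0\,dh\,du\prod_i\frac{da_i}{a_i},
\]
where $dh$ and $du$ are Lebesgue measure in the free entries.

\begin{lemma}\label{broad}
Let $\eps>0$. There are $c_0>0$ and a finite family of tuples $(U_1,\dots,U_s)$ of balls in $B(0,1)$, any $n+1$ balls of a tuple being transversal, such that
\[
|Tf(\xi)|^q\lc\sum_{(U_j)}\int_{\mathcal G_0}|g|^{-\eps q}\min_jM_{g(U_j)}(\xi)^q\,dg .
\]
Here $\mathcal G_0\subset\mathcal G$ is a set on which $x_0$ and $\ell$ are bounded. The family and $\mathcal G_0$ do not depend on $f$, $\xi$ or the coefficients of $\Phi$.
\end{lemma}

\begin{proof}
Fix a smooth $\chi_0$ which equals $1$ on $[0,1]^n$ and is supported in $B(0,2\sqrt n)$. Fix $\xi$ with $Tf(\xi)\ne0$. Among the ellipsoids contained in $\overline B(0,6n)$, choose $\theta$ so that $|\theta|^{-\eps}M_\theta$ is at least half of its supremum. Then $|Tf(\xi)|\lc|\theta|^{-\eps}M_\theta$. Write $\theta=g(B)$, where $B=\overline B(0,1/2)$ and $g\in\mathcal G$. Choose a bump $\psi$ on $\theta$ with $|T(f\psi)(\xi)|\ge M_\theta/2$.

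Let $\delta>0$ be small, and put $\rho=\delta^{n+1}$. Cover $B$ by $O(\rho^{-n})$ balls $U$ of radius $\rho$ centered in $B$, and take a smooth partition of unity adapted to them. Call $U$ {\it large} if $M_{g(U)}\ge\rho^{n+1}M_\theta$. We claim that the centers of the large balls do not all lie within $\delta$ of a union of $(s+1)^n$ hyperplanes.

Suppose they do. Take cutoff functions which equal $1$ on the $2\delta$-neighborhoods of these hyperplanes and are bounded multiples of bumps on their $3\delta$-neighborhoods. Let $\chi_l$, $l\ge1$, be their compositions with $g^{-1}$. On the support of $f$,
\[
\psi=\psi\prod_{l\ge1}(1-\chi_l)+\sum_{S\ne\emptyset}\pm\,\psi\chi_0\prod_{l\in S}\chi_l .
\]
The first term vanishes on $g(U)$ for every large $U$. By the partition of unity, it contributes $O(\rho)M_\theta$ to $T(f\psi)(\xi)$. Each of the other terms is $O(1)$ times a bump on an ellipsoid $\theta'\subset\overline B(0,6n)$ with $|\theta'|\lc\delta|\theta|$. By the choice of $\theta$, it contributes $O(\delta^\eps)M_\theta$. The implied constants do not depend on $\delta$, so we get a contradiction once $\delta$ is small. Fix such a $\delta$.

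By the claim we may choose $s$ large balls successively, with each center at distance at least $\delta$ from the affine span of any $n$ or fewer previous centers. Any $n+1$ centers then span a simplex of volume at least $\delta^n/n!$. Since $\rho=\delta^{n+1}$, the doubles $U_j$ of these balls are transversal, with $c_0=\delta^n/(2\,n!)$.

If $g_1$ lies in a fixed small neighborhood of the identity of $\mathcal G$, then $g_1(U_j)$ contains the $j$th chosen ball. Hence $M_\theta\lc\min_jM_{gg_1(U_j)}$. Averaging over $g_1$ completes the proof.
\end{proof}

{\sl Rescaling.} Fix $g\in\mathcal G_0$ and one of the tuples. The polynomials $a^{-\alpha}\phi_\alpha\circ g$ are monic of type $\alpha$. Call this system $\Phi_g$. Expanding a bump in a Fourier series gives
\[
M_{g(U_j)}(\xi)\lc|g|\sum_{m\in\Z^n}(1+|m|)^{-n-1}\Big|\int_{U_j}e^{i\xi\cdot\Phi(gy)}f(gy)e^{im\cdot y}\,dy\Big| .
\]
We make the substitution $\xi_\alpha\mapsto a^{-\alpha}\xi_\alpha$ and apply Proposition \ref{multi} to $\Phi_g$. This gives
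\begin{equation}\label{resc}
\int\prod_{j=1}^sM_{g(U_j)}^2\,d\xi\lc|g|^{2s}\,\|\Phi_g\|^{-\eta}\prod_ia_i^{-K_i}\lc|g|^{2s}\,|u|^{-n^2}\prod_ia_i^{-K_i'}.
\end{equation}
For the monomial system the last step follows from Lemma \ref{oblique}, because $\|\Phi_g\|=\|\ell\|_D\prod a_i^{-K_i}$. For a general monic system with one block it follows from $\|\Phi_g\|\ge1$ and $|u|=1$.

\medskip
{\sl Summation of the estimates.} Put $\theta_g=g(B(0,1))$. Then
\[
\min_jM_{g(U_j)}^q\le|F\cap\theta_g|^{q-2s}\prod_jM_{g(U_j)}^2 .
\]
Since $q-2s>1$, we have for fixed $\ell$
\[
|g|^{-1}\int|F\cap\theta_g|^{q-2s}\,dx_0\lc|F|\min(|F|,|g|)^{q-2s-1}.
\]
The function $|u|^{-n^2}$ is integrable in $u$. The $i$th row of $h$ has $r_i-1$ free entries, and on $\mathcal G_0$ they are $O(1/a_i)$. So Lemma \ref{broad}, \eqref{resc} and \eqref{Kprime} give
\[
\|Tf\|_q^q\lc|F|\int_{a_i\lc1}|g|^{2s-\kappa-\eps q}\min(|F|,|g|)^{q-2s-1}\prod_i\frac{da_i}{a_i}.
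\]
For small $\eps$,
\[
\min(|F|,|g|)^{q-2s-1}\le|g|^{\kappa-2s+2\eps q}\,|F|^{q-\kappa-1-2\eps q},
\]
since both exponents on the right are nonnegative. The remaining integral of $|g|^{\eps q}$ converges. This proves \eqref{restricted} and the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{large}, $K>N$. So the lower bounds and the negative statements follow from Proposition \ref{lower} and the homogeneity argument. For the upper bound in $(i)$ use one block.

In $(ii)$, if the $K_i$ are distinct, number the variables so that the $K_i$ decrease and use one block. In the other case use $n$ blocks. Either way $\kappa=K$. For a box, counting the pairs with difference $m(e_i-e_j)$ and those with difference $me_i$ shows that $K_{ij}\le K_i\,k_j/(k_j+1)$. Hence $K-K_{ij}\ge K/(k+1)\ge N/4$.

For $(iii)$, write $i\sim j$ if membership in $\Pi$ is unchanged by moving parallel to $e_i-e_j$ within $[0,\infty)^n$. This is an equivalence relation. After renumbering the variables we take its classes as blocks. The space $V_D$ is invariant under linear substitutions within each block, so $r_i\le n_i$. If $i\not\sim j$, there are $x\in\Pi$ and $y\in[0,\infty)^n\setminus\Pi$ on a line parallel to $e_i-e_j$. Moving both slightly toward an interior point of $\Pi$ gives an open set of such pairs. So the number \eqref{defect} tends to infinity with $\lambda$, and \eqref{gap} holds for large $\lambda$.
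\end{proof}

\section{Proof of Theorem \ref{boxthm}}

Since $K+1>N$, the divergence follows from Proposition \ref{lower}. For the convergence we use the stationary set theorem of Basu, Guo, Zhang and Zorin-Kranich (\cite{BGZZ}, Theorem 1.1). For polynomials $P$ of bounded degree it states that
\[
\Big|\int_{[0,1]^n}e^{iP(x)}dx\Big|\lc\sup_{\tau\in\R}|\{x\in[0,1]^n:\ \tau\le P(x)\le\tau+1\}| .
\]
The $q$th power of the right side is at most $\int_\R|E_{P+\xi_0}|^q\,d\xi_0$. So it suffices to show that
\begin{equation}\label{boxgoal}
\int_{V_D}|E_P|^q\,dP<\infty,\qquad q>K+1 .
\end{equation}

Number the variables so that $k_1\le\dots\le k_n=k$. For $0\le m\le n$ let $V_m$ consist of the polynomials in $V_D$ which involve only $x_1,\dots,x_m$, and let $N_m=\dim V_m$. For $P\in V_m$ we regard $E_P$ as a subset of $[0,1]^m$.

\medskip
{\sl Spread sets.} Let $0<\eps<1$. We call $E\subset[0,1]^m$ {\it spread} if $|E\cap\theta|\le|\theta|^\eps|E|$ for every product $\theta$ of dyadic intervals. Put $H(P)=|E_P|$ if $E_P$ is spread, and $H(P)=0$ otherwise.

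We say that $a\ge1$ is {\it admissible for $V_m$} if, for every $\eps$, there is a function $H^*\in L^a(V_m)$ such that
\[
H(P+Q)\le H^*(P)\quad\text{whenever }P,Q\in V_m\text{ and }\sup_{[0,1]^m}|Q|\le1 .
\]
We may take $H^*\le1$, so all larger exponents are then admissible too. For $V_0=\R$ the exponent $1$ is admissible.

Let $\theta$ have sides $\delta_1,\dots,\delta_m$, and let $P_\theta$ be the composition of $P$ with the natural affine map of $[0,1]^m$ onto $\theta$. The map $P\mapsto P_\theta$ of $V_m$ has determinant $\prod\delta_i^{k_iN_m/2}$.

Given a dyadic cube $R$, choose $\theta\subset R$ to maximize $|\theta|^{-\eps}|E_P\cap\theta|$. Then $E_{P_\theta}$ is spread. Hence
\begin{equation}\label{twoends}
|E_P\cap R|^a\le\sum_{\theta\subset R}|\theta|^{(1-\eps)a}H(P_\theta)^a .
\end{equation}
There are at most $\prod\delta_i^{-1}$ boxes $\theta$ with given sides. Integrating \eqref{twoends} with $\eps$ small, we see that
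\begin{equation}\label{crit}
\int_{V_m}|E_P|^a\,dP<\infty\quad\text{if $a$ is admissible and }a>1+k_iN_m/2\text{ for all }i\le m .
\end{equation}
So \eqref{boxgoal} will follow if every exponent greater than $K$ is admissible for $V_n$.

\begin{lemma}\label{select}
Let $\Psi(z_1,\dots,z_M)$, $z_j\in\R^m$, be a polynomial which is invariant under simultaneous translation of the $z_j$. Assume that, for each $i$, it is homogeneous in their $i$th coordinates. Assume also that it does not vanish identically when all $z_j$ lie on the line $\R\one$. Then there is a finite family of tuples $(R_1,\dots,R_M)$ of dyadic cubes, with $|\Psi|\gc1$ on each product $\prod R_j$, such that every spread set $E$ satisfies $\min_j|E\cap R_j|\gc|E|$ for one of the tuples.
\end{lemma}

\begin{proof}
Normalized Lebesgue measure on a spread set of positive measure belongs to the weak$^*$ compact set of probability measures $\sigma$ on $[0,1]^m$ with $\sigma\{|x_i-\tau|<\delta\}\le C\delta^\eps$ for all $i,\tau,\delta$. We claim that for each such $\sigma$ there are points $z_j\in\operatorname{supp}\sigma$ with $\Psi(z)\ne0$. Small neighborhoods of these points have mass bounded below for all measures near $\sigma$. So the lemma follows from the claim by compactness.

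The support of $\sigma$ does not lie in finitely many hyperplanes $\{x_i=\tau\}$. So its complex Zariski closure has an irreducible component $Z$ on which no coordinate is constant. If the claim fails, $\Psi$ vanishes on $Z^M$. Take a holomorphic arc $\gamma$ in $Z$ with $\gamma_i'(0)\ne0$ for all $i$. Then $\Psi(\gamma(\delta t_1),\dots,\gamma(\delta t_M))=0$ for small $\delta$. Divide by $\delta^{\deg\Psi}$ and let $\delta\to0$. By invariance and homogeneity we get $\Psi(t_1\one,\dots,t_M\one)=0$ for all $t_j$, a contradiction.
\end{proof}

{\sl The inductive step.} A polynomial in $V_m$ is determined by its restrictions to $k_m+1$ slices $x_m=t_j$. If we apply \eqref{crit} on each slice, we pay the term $+1$ once per slice. This is too much when the largest degree is repeated. In that case we use $k$ further points of $E_P$. They cost $k$ in the exponent, but they save $k^2$.

\begin{lemma}\label{step}
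Let $a$ be admissible for $V_{m-1}$.

$(i)$ If $a>1+k_iN_{m-1}/2$ for all $i<m$, then $(k_m+1)a$ is admissible for $V_m$.

$(ii)$ If $k_{m-1}=k_m=k$ and
\[
a>1+\frac{kN_{m-1}}2-\frac{k^2}{k+1},
\]
then $(k+1)a+k$ is admissible for $V_m$.
\end{lemma}

\begin{proof}
Write points of $\R^m$ as $(x',t)$, and cubes as $R_j=R_j'\times I_j$. If $\sup|Q|\le1$, then $E_{P+Q}\subset E_{P/2}$. So for any $\Psi$ as in Lemma \ref{select} we may take
\[
H^*(P)=C\sum_{(R_j)}\min_j|E_{P/2}\cap R_j| .
\]
By Jensen's inequality,
\begin{equation}\label{slice}
|E_P\cap R_j|^a\le\int_{I_j}|E_{P(\cdot,t_j)}\cap R_j'|^a\,dt_j .
\end{equation}
If $t_0,\dots,t_{k_m}$ are separated, then $P\mapsto(P(\cdot,t_j))_j$ is an isomorphism of $V_m$ onto $V_{m-1}^{k_m+1}$, with determinant bounded away from zero.

For $(i)$, let $\Psi$ be the Vandermonde determinant of the last coordinates of $k_m+1$ points. Then $\int\prod_j|E_P\cap R_j|^a\,dP$ is finite by \eqref{slice} and \eqref{crit}.

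For $(ii)$, consider points $z_j=(z_j',t_j)$, $0\le j\le k$, and $y_1,\dots,y_k$ in $\R^m$. Put
\[
Q_j(x',t)=\prod_{l\ne j}(t-t_l)\prod_{i<m}(x_i-z_{j,i}')^{k_i}\in V_m .
\]
Let $\Psi$ be the product of the Vandermonde determinant of the $t_j$ and the $k+1$ maximal minors of the $k\times(k+1)$ matrix $(Q_j(y_l))$. It has the invariance and homogeneity required in Lemma \ref{select}. If $z_j=t_j\one$, then
\[
Q_j(t\one)=(t-t_j)^{d-1}\prod_{l=0}^k(t-t_l),\qquad d=\sum_{i<m}k_i\ge k .
\]
For distinct $t_j$, any $k$ of these polynomials in $t$ are linearly independent, since $k\le d$. So no factor of $\Psi$ vanishes identically on tuples in $\R\one$, and Lemma \ref{select} applies.

Denote the cubes of a tuple by $R_0,\dots,R_k,Y_1,\dots,Y_k$. We must show that
\[
\int_{V_m}\prod_{j=0}^k|E_P\cap R_j|^a\prod_{l=1}^k|E_P\cap Y_l|\,dP<\infty .
\]
We use \eqref{slice}, and then \eqref{twoends} in dimension $m-1$, with a new $\eps$ which may be as small as we like. From now on $H$ and $H^*$ refer to $V_{m-1}$ and to this $\eps$. It suffices to bound
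\begin{equation}\label{sumtheta}
\sum_{\theta_0\subset R_0'}\cdots\sum_{\theta_k\subset R_k'}\mathcal I(\theta_0,\dots,\theta_k)\prod_j|\theta_j|^{(1-\eps)a}
\end{equation}
uniformly for $t_j\in I_j$ and $y_l\in Y_l$, where
\[
\mathcal I(\theta_0,\dots,\theta_k)=\int_{V_m}\prod_{j=0}^kH\big(P(\cdot,t_j)_{\theta_j}\big)^a\prod_{l=1}^k\chi_{[-1,1]}(P(y_l))\,dP .
\]

Let $\theta_j$ have sides $\delta_{j,i}$, and put $\omega_j=\prod_i\delta_{j,i}^{k_i}$. Form the $Q_j$ with points $z_j'\in\theta_j$. Then $|Q_j|\le\omega_j$ on $\theta_j\times\{t_j\}$, and $Q_j$ vanishes on the other slices. Fix an index $j_0$. In $\mathcal I$ replace $P$ by
\[
P+\sum_{j\ne j_0}s_jQ_j/\omega_j,
\]
which does not change the integral, and average over $s\in[-1,1]^k$.

For every $s$, the $j$th factor $H$ is at most $H^*(P(\cdot,t_j)_{\theta_j})$. The minor of $(Q_j(y_l))$ which omits $j_0$ is bounded away from zero. So the average of the product of characteristic functions is $O(\prod_{j\ne j_0}\omega_j)$. Integrating in $P$ now gives
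\[
\mathcal I\lc\prod_{j\ne j_0}\omega_j\prod_{j=0}^k\omega_j^{-N_{m-1}/2}.
\]
Take the geometric mean over $j_0$. Then \eqref{sumtheta} is at most a constant times the $(k+1)$st power of
\[
\sum_\theta\prod_{i<m}\delta_i^{(1-\eps)a-k_i\left(\frac{N_{m-1}}2-\frac k{k+1}\right)}.
\]
Since $k_i\le k$ and $N_{m-1}\ge2$, all exponents exceed $1$ when $\eps$ is small. So the sum converges.
\end{proof}

{\sl Completion of the proof.} Say that $V_m$ {\it saves} $\sigma$ if every $a>kN_m/2-\sigma$ is admissible for it. The space $V_0$ saves $k/2-1$.

Suppose that $V_{m-1}$ saves $k/2-1$ and that $k_i<k$ for all $i<m$. For such $i$,
\[
(k-k_i)N_{m-1}\ge(k-k_i)(k_i+1)\ge k .
\]
So every $a>kN_{m-1}/2-(k/2-1)$ satisfies the hypothesis of Lemma \ref{step}$(i)$, and $V_m$ saves $(k_m+1)(k/2-1)$. Let $m$ be the first index with $k_m=k$. By induction, $V_m$ saves $(k+1)(k-2)/2$. If $k=2$ and this index is $n$, then $V_n$ saves $0$, as required.

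If $k\ge3$, then $(k+1)(k-2)/2\ge k-1$. At each later step $k_{m-1}=k_m=k$. If $V_{m-1}$ saves $k-1$, then it saves the smaller number $k^2/(k+1)-1$. By Lemma \ref{step}$(ii)$, $V_m$ saves
\[
(k+1)\Big(\frac{k^2}{k+1}-1\Big)-k=k^2-2k-1\ge k-1 .
\]
Hence $V_n$ saves $k-1$. In particular every exponent greater than $K=kN_n/2$ is admissible, and \eqref{boxgoal} follows from \eqref{crit}. \qed

\begin{thebibliography}{99}

\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, {\it Trigonometric sums in number theory and analysis}, de Gruyter, Berlin, 2004.

\bibitem{BH} J.-G. Bak and S. Ham, {\it Restriction of the Fourier transform to some complex curves}, arXiv:1111.6409.

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem{BS} C. Bi and R. Sun, {\it $L^p$ integrability of functions with Fourier support on high codimension manifolds}, arXiv:2610.39739.

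\bibitem{BG} J. Bourgain and L. Guth, {\it Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem{BrG} Yu. A. Brudnyi and M. I. Ganzburg, {\it On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 37} (1973), 344--355.

\bibitem{Bu} D. Burguet, {\it A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. {\bf 168} (2008), 291--316.

\bibitem{Cha} M. A. Chakhkiev, {\it On the convergence exponent of the singular integral in the multi-dimensional analogue of Tarry's problem}, Izv. Math. {\bf 67} (2003).

\bibitem{dD} J. de Dios Pont, {\it A geometric lemma for complex polynomial curves with applications in Fourier restriction theory}, arXiv:2003.14140.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, {\it Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001), 525--556.

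\bibitem{Dr} S. W. Drury, {\it Restrictions of Fourier transforms to curves}, Ann. Inst. Fourier {\bf 35} (1985), 117--123.

\bibitem{Gre} P. T. Gressman, {\it On the Oberlin affine curvature condition}, Duke Math. J. {\bf 168} (2019), 2075--2126.

\bibitem{Gro} M. Gromov, {\it Entropy, homology and semialgebraic geometry}, Ast\'erisque {\bf 145--146} (1987), 225--240.

\bibitem{Ik} I. A. Ikromov, {\it On the convergence exponent of trigonometric integrals}, Proc. Steklov Inst. Math. {\bf 218} (1997).

\bibitem{Ja} I. Sh. Jabbarov, {\it On the convergence exponent of the special integral of two dimensional Tarry's problem}, arXiv:1302.3888.

\bibitem{Mo} G. Mockenhaupt, {\it Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Universit\"at Siegen, 1996.

\bibitem{Ob} D. M. Oberlin, {\it Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. {\bf 51} (2003), 13--26.

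\bibitem{Wo} T. Wolff, {\it An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana {\bf 11} (1995), 651--674.

\bibitem{Wr} J. Wright, {\it A theory of complex oscillatory integrals: a case study}, preprint, 2020.

\bibitem{Za} V. P. Zaharjuta, {\it Transfinite diameter, \v Ceby\v sev constants, and capacity for compacta in $\C^n$}, Math. USSR-Sb. {\bf 25} (1975), 350--364.

\end{thebibliography}

\end{document}
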